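\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{Med}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The concentration profile of an arbitrary product measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the concentration profile of every product probability measure on $\R^n$, up to universal constants in the radius and in the exponent. For convex sets this is done in every symmetric norm, and for Borel sets in the Euclidean norm. The formulas are explicit in the quantiles of the marginals, on which nothing is assumed.
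\end{abstract}

\section{Introduction}

The basic question about concentration of measure is how far apart two sets of given measure can be. Let $\mu$ be a Borel probability measure on $\R^n$, and let $\|\cdot\|$ be a \emph{symmetric norm}, that is, a norm invariant under permutations and sign changes of the coordinates. For $p\ge1$ put
\begin{align*}
 r(p)&=\sup\{\dist(A,B):\ A \text{ closed and convex},\ \mu(A)\ge 1/2,\ \mu(B)\ge e^{-p}\},\\
 R(p)&=\sup\{\dist(A,B):\ A \text{ closed and convex},\ \mu(A)\ge e^{-p},\ \mu(B)\ge e^{-p}\},
\end{align*}
where $B$ is Borel and distances are measured in $\|\cdot\|$. Thus $r$ is the inverse of the concentration profile for convex sets, and $R\ge r$ controls both tails of convex Lipschitz functions. We write $\bar r,\bar R$ for the same quantities with $A$ an arbitrary Borel set and with the Euclidean norm $|\cdot|_2$. The unit ball of $\ell_q^n$ is $B_q^n$. The letters $C,c$ denote positive universal constants which may change from line to line.

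For product measures there are two classical results, and we shall use both. Let $\nu$ be the measure with density $\frac12e^{-|x|}$, let $\nu_n=\nu^{\otimes n}$, and set
\[
 \vp_0(t)=\begin{cases} t^2/2,& |t|\le 1,\\ |t|-1/2,& |t|>1.\end{cases}
\]
Maurey \cite{M} proved that $\nu_n$ satisfies the infimum convolution inequality with the cost $c\sum_i\vp_0(x_i)$. This gives the two-level concentration of Talagrand \cite{T1}: for a Borel set $F$ and $q>0$,
\begin{equation}\label{maurey}
 \nu_n\Big(\Big\{x:\ \sum_i\vp_0(x_i-y_i)>q\ \text{ for all }y\in F\Big\}\Big)\le \frac{e^{-cq}}{\nu_n(F)}.
\end{equation}
The second result is the convex distance inequality \cite[Theorem 4.1.1]{T2}. It implies that if $M$ is a product probability measure and $M(A),M(B)\ge e^{-q}$, then there are $y\in B$ and a finitely supported probability measure $\pi$ on $A$ with
\begin{equation}\label{talagrand}
 \sum_i \pi(\{x:\ x_i\ne y_i\})^2\le 8q .
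\end{equation}

Much of the later work identifies the marginals for which such bounds are dimension free. For Borel sets the answer is the Poincar\'e inequality \cite{BL,GRS}, and finer rates are described in \cite{G}. For convex sets, Feldheim, Marsiglietti, Nayar and Wang \cite{FMNW}, building on \cite{BG}, showed that a symmetric measure $\eta$ on $\R$ satisfies the convex infimum convolution inequality with a dilate of $\vp_0$ exactly when
\begin{equation}\label{class}
 \eta[x+h,\infty)\le\lambda\,\eta[x,\infty),\qquad x\ge0,
\end{equation}
for some $h>0$ and $\lambda<1$. Gozlan, Roberto, Samson, Shu and Tetali \cite{GRSST} treated general convex costs. For log-concave marginals \cite{LW}, and in the convex case for marginals with log-concave tails \cite{SST}, the optimal cost is determined by linear functions.

If \eqref{class} fails, concentration depends on the dimension. Even if it holds, the dimension-free bound can be far from the truth for a given $n$. Here the known results are of a more special kind. Regular heavy tails are studied in \cite{BCR}, and asymptotics for powers of a fixed space in \cite{ABS,AYZ}. Huang and Tikhomirov \cite{HT} found the worst convex concentration over the class of subgaussian marginals, and over some related classes. None of these results gives the profile of a \emph{given} product measure in a \emph{given} dimension. The purpose of this article is to compute it.

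From now on $\mu=\mu_1\otimes\dots\otimes\mu_n$, where the $\mu_i$ are arbitrary Borel probability measures on $\R$. We fix non-decreasing maps $U_i:\R\to\R$ pushing $\nu$ forward to $\mu_i$. These are the quantile functions on a logarithmic scale. We need a weighted version of the $k$-th largest element.

\begin{definition}
Let $a=(a_{i,m})_{1\le i\le n,\,m\in\Z}$ be non-negative numbers. Put $\ell_i(h)=\min\{|m|: a_{i,m}\ge h\}$, with $\min\emptyset=\infty$, and
\[
 a^{[k]}=\max\Big\{h\ge0:\ \sum_{i=1}^n e^{-\ell_i(h)}\ge k\Big\},\qquad k=1,\dots,n .
\]
\end{definition}

\noindent The maximum exists, since the sum is left-continuous in $h$ and decreases from $n$ to $0$. If $a_{i,m}=a_m$ does not depend on $i$, then simply $a^{[k]}=\max\{a_m:\ |m|\le\ln(n/k)\}$.

\begin{definition}
Let $\omega_i(m,t)=U_i(m+t)-U_i(m-t)$. Set $H_k(t)=(\omega_i(m,t))_{i,m}^{[k]}$ for $t\ge1$, and $H_k(t)=tH_k(1)$ for $0\le t<1$. Define
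\[
 \rho(p)=\sup\Big\{\big\|(H_1(t_1),\dots,H_n(t_n))\big\|:\ t_1\ge\dots\ge t_n\ge0,\ \ \sum_k\vp_0(t_k)\le p\Big\}.
\]
\end{definition}

\noindent Our main result is the following.

\begin{thm}\label{convex}
For every product measure $\mu$ on $\R^n$, every symmetric norm and every $p\ge1$,
\[
 R(p)\le C\rho(Cp)\qquad\text{and}\qquad \rho(p)\le C\,r(Cp).
\]
The second inequality is witnessed by sets of the form $A=\{x:\ \sum_i g_i(x_i)\le a\}$ with convex $g_i:\R\to\R$.
\end{thm}

For Borel sets the fine structure of the quantiles matters, and one more term is needed.

\begin{definition}
For $0\le t\le1$ let $\gamma_i(m,t)=\big(\int_m^{m+1}(U_i(s+t)-U_i(s))^2\dd s\big)^{1/2}$ and $L_k(t)=(\gamma_i(m,t))_{i,m}^{[k]}$. Define
\[
 \sigma(p)=\sup\Big\{\Big(\sum_k L_k(t_k)^2\Big)^{1/2}:\ 1\ge t_1\ge\dots\ge t_n\ge0,\ \ \sum_kt_k^2\le p\Big\}.
\]
\end{definition}

\begin{thm}\label{borel}
For every product measure $\mu$ on $\R^n$ and every $p\ge1$, with $\rho$ computed in the Euclidean norm,
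\[
 \bar R(p)\le C\big(\rho(Cp)+\sigma(Cp)\big)\qquad\text{and}\qquad \rho(p)+\sigma(p)\le C\,\bar r(Cp).
\]
\end{thm}

Theorem \ref{convex} identifies the body which replaces $\sqrt p\,B_2^n+pB_1^n$ for a general product measure. Let $D_p$ be the closed convex hull of all signed permutations of the vectors $(H_k(t_k))_k$ appearing in the definition of $\rho(p)$.

\begin{cor}\label{body}
Let $p\ge1$. Every closed convex set $A$ with $\mu(A)\ge e^{-p}$ satisfies
\[
 \mu(A+CD_{Cp})\ge1-e^{-p}.
\]
Conversely, let $D$ be the unit ball of a symmetric norm. If $\mu(A+D)>1-e^{-Cp}$ for all closed convex $A$ with $\mu(A)\ge1/2$, then $D_p\subset CD$.
\end{cor}

\begin{cor}\label{functions}
Let $p\ge1$. If $f$ is convex and $1$-Lipschitz in a symmetric norm, then
\[
 \mu(\{|f-\med_\mu f|>C\rho(Cp)\})\le2e^{-p}.
\]
Some such $f$, with median $0$, satisfies $\mu(\{f\ge c\rho(p)\})\ge e^{-Cp}$. Both assertions hold for the class of all Euclidean $1$-Lipschitz functions if $\rho$ is replaced by $\rho+\sigma$.
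\end{cor}

\noindent In particular, under a product measure the worst lower tail of a convex Lipschitz function is never heavier than the worst upper tail, up to constants.

Let us say what is borrowed and what is not covered. Increments of the maps $U_i$ are the standard tool in the dimension-free theory \cite{BH,G,GRSST}. The sequential coupling in Section \ref{sec3} is Marton's \cite{Ma}. Comparing the order statistics of independent variables with a deterministic rearrangement is a familiar device, see \cite{MS}. The factor $C$ in front of $p$ can be absorbed when $\rho$ and $\sigma$ are doubling; for polynomial tails it means that the exponent is found only up to a constant. We do not treat non-symmetric norms, nor dependent coordinates. In particular we say nothing about the conjecture of \cite{LW} for general log-concave measures, for which see the recent progress in \cite{Z}.

Theorem \ref{convex} is proved in Section \ref{sec2} and Theorem \ref{borel} in Section \ref{sec3}. Section \ref{sec4} contains the proofs of the corollaries and some examples.

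\section{Proof of Theorem \ref{convex}}\label{sec2}

By homogeneity we assume $\|e_1\|=1$. Then $\|x\|\ge\max_i|x_i|$ and $H_1(t)\le\rho(t)$ for $t\ge1$. The numbers $H_k(t)$ and $L_k(t)$ are non-increasing in $k$ and non-decreasing in $t$. Let $E=(E_1,\dots,E_n)$ have law $\nu_n$. With $U(x)=(U_i(x_i))_i$, the vector $X=U(E)$ has law $\mu$.

We use three elementary facts. First, $\vp_0(a+b)\le2\vp_0(a)+2\vp_0(b)$, and $\vp_0(ba)\le b^2\vp_0(a)$ for $b\ge1$. Second, let $x^*$ be the non-increasing rearrangement of $(|x_i|)$. Splitting $x^*$ into $q$ subsequences shows that for any symmetric norm
\begin{equation}\label{split}
 x^*_{q(k-1)+1}\le y_k\ \text{ whenever } q(k-1)<n\qquad\Longrightarrow\qquad \|x\|\le q\|y\|.
\end{equation}
Third, if independent events have total probability at most $m$, then
\begin{equation}\label{poisson}
 \Pp(\text{at least $j$ of them occur})\le m^j/j!\le(em/j)^j .
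\end{equation}

For $K\in\Z^n$ write $b_i(t)=\max\{\gamma_i(m,t):\ |m-K_i|\le5\}$. We call $K$ \emph{regular} if for all $k=1,\dots,n$
\begin{align}
 \#\{i:\ \omega_i(K_i,w)>H_k(2w+3)\}&\le2k-2, && w=1,2,\dots,\label{reg1}\\
 \#\{i:\ b_i(2^{-j})>L_k(2^{-j})\}&\le 3000k, && j=0,1,\dots,k.\label{reg2}
\end{align}
Condition \eqref{reg2} is needed only in Section \ref{sec3}.

\begin{lem}\label{regular}
Let $K_i$ be the integer nearest to $E_i$. Then $K$ is regular with probability at least $1/2$.
\end{lem}

\begin{proof}
Fix $k,w$ and $h>H_k(2w+3)$. Put $d=w+3$ and $\ell_i=\min\{|m|:\ \omega_i(m,w)\ge h\}$. If $|m'-m|\le d$, then $\omega_i(m',w+d)\ge\omega_i(m,w)$. By the choice of $h$ we therefore have
\[
 \sum_i e^{-(\ell_i-d)_+}<k .
\]
So at most $k-1$ indices have $\ell_i\le d$, and the other indices satisfy $\sum e^{-\ell_i}<ke^{-d}$. Moreover,
\[
 \Pp(\omega_i(K_i,w)\ge h)\le\Pp(|K_i|\ge\ell_i)\le e^{1/2-\ell_i}.
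\]
By \eqref{poisson}, the probability that $\omega_i(K_i,w)\ge h$ for at least $2k-1$ indices is at most $(2e^{1-d})^k=(2e^{-2-w})^k$. Let $h$ decrease to $H_k(2w+3)$ and sum over $k,w\ge1$. We see that \eqref{reg1} fails with probability at most $1/4$.

Now let $h>L_k(2^{-j})$ and $\ell_i=\min\{|m|:\ \gamma_i(m,2^{-j})\ge h\}$. Then
\[
 \sum_i\Pp(b_i(2^{-j})\ge h)\le\sum_i\Pp(|K_i|\ge\ell_i-5)\le e^6k .
\]
Since $3000>e^8$, the bound \eqref{poisson} shows in the same way that \eqref{reg2} fails with probability at most $\sum_k(k+1)e^{-3000k}\le1/4$.
\end{proof}

\begin{lem}\label{determ}
Let $K$ be regular, let $p\ge1$, and let $\tau_i\ge0$ satisfy $\sum_i\vp_0(\tau_i)\le p$. Then the vector $v_i=\min\{\tau_i,1\}\,\omega_i(K_i,\tau_i+3)$ satisfies $\|v\|\le C\rho(Cp)$.
\end{lem}

\begin{proof}
At most $k-1$ indices have $\tau_i>\tau_k^*$. Applying \eqref{reg1} with $w=\lceil\tau_k^*\rceil+3$ we get
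\[
 v^*_{3k-2}\le\min\{\tau^*_k,1\}H_k(2\tau_k^*+11)\le H_k\big(13\tau_k^*\1_{\{\tau_k^*\ge1\}}\big)+z_k,
 \qquad z_k=\min\{\tau_k^*,1\}H_k(13).
\]
The first term on the right defines a vector of norm at most $\rho(169p)$. By \eqref{split} it remains to bound $\|z\|$.

If $\omega_i(m,13)\ge h$, then $\omega_i(m',1)\ge h/13$ for one of the $13$ integers $m'=m-12,m-10,\dots,m+12$. Hence, with $q=\lceil e^{12}\rceil$, we have $H_j(13)\le13H_k(1)$ whenever $j\ge qk$. Thus $z_j\le13H_k(\min\{\tau_k^*,1\})$ for $qk\le j<q(k+1)$, while $z_j\le H_1(13)\le\rho(13)$ for $j<q$. It follows that $\|z\|\le q\rho(13)+13q\rho(p)$.
\end{proof}

The next lemma moves two large sets into a common window around a regular point. Let $\xi$ be independent of $E_1$, with a symmetric log-concave density $\varrho$ supported on $[-1,1]$. For $s\in\R$ let $P_s$ be the law of $E_1$ given $E_1+\xi=s$. Its density is proportional to $e^{-|x|}\varrho(s-x)$. For $s\in\R^n$ put $P_s=\bigotimes_iP_{s_i}$.

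\begin{lem}\label{window}
Let $\nu_n(F),\nu_n(F')\ge e^{-p}$, where $p\ge1$. There exist $s,s'\in\R^n$, a regular $K$, and $u_i\ge|s_i-s_i'|$ such that
\[
 P_s(F)\ge\tfrac12e^{-p},\qquad P_{s'}(F')\ge\tfrac12e^{-p},\qquad\sum_i\vp_0(u_i)\le Cp,
\]
and both $P_{s_i}$ and $P_{s_i'}$ are supported in $I_i=[K_i-u_i-3,K_i+u_i+3]$.
\end{lem}

\begin{proof}
The value of $\varrho$ at the $a$-quantile of $\xi$ is a concave function of $a\in(0,1)$, and it is at least $1/2$ at $a=1/2$. So it is at least $\min\{a,1-a\}$, which is the corresponding function for $\nu$. Hence the increasing map $T$ pushing $\nu$ to the law of $\xi$ is $1$-Lipschitz.

For $x\in\R^{2n}$ put $S_i(x)=x_i+T(x_{n+i})$. The mean of $P_{S(x)}(F)$ under $\nu_{2n}$ is $\nu_n(F)$. So the set $G=\{x:\ P_{S(x)}(F)\ge e^{-p}/2\}$ has measure at least $e^{-p}/2$. Define $G'$ from $F'$ in the same way. By \eqref{maurey} and Lemma \ref{regular} there are $x\in\R^{2n}$, $y\in G$ and $y'\in G'$ such that the rounding $K$ of $(x_1,\dots,x_n)$ is regular and
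\[
 \sum_j\vp_0(x_j-y_j)\le Cp,\qquad\sum_j\vp_0(x_j-y'_j)\le Cp .
\]
Take $s=S(y)$, $s'=S(y')$ and $u_i=|s_i-S_i(x)|+|s_i'-S_i(x)|$. Since $|S_i(x)-K_i|\le3/2$, all the assertions follow.
\end{proof}

For the lower bounds we perturb the law of $E$. Write $\mathcal H$ for relative entropy. If a random vector $E'$ has $\mathcal H(\mathrm{law}(E')\,|\,\nu_n)\le Cp$, then for every Borel set $B$
\begin{equation}\label{change}
 \Pp(U(E')\in B)\ge1/4\qquad\Longrightarrow\qquad\mu(B)\ge e^{-C'p}.
\end{equation}
This follows from the standard inequality $Q(F)\ln(1/P(F))\le\mathcal H(Q|P)+\ln2$.

\begin{proof}[Proof of Theorem \ref{convex}]
We first prove the upper bound. Let $A$ be convex and $\mu(A),\mu(B)\ge e^{-p}$. Apply Lemma \ref{window} to $F=U^{-1}(A)$ and $F'=U^{-1}(B)$, with $\varrho(x)=\cos^2(\pi x/2)\1_{[-1,1]}(x)$.

For real $a$, the square root of the density of $P_a$ is the $L^2$-normalization of $q_a(x)=e^{-|x|/2}\sqrt{\varrho(a-x)}$. The function $\sqrt\varrho$ is Lipschitz on $\R$. So for $|a-a'|\le1$ we have $\|q_a-q_{a'}\|_2\le C|a-a'|e^{-|a|/2}$, and also $\|q_a\|_2\ge ce^{-|a|/2}$. Identifying measures with their densities, we obtain $\int(\sqrt{P_a}-\sqrt{P_{a'}})^2\le C\vp_0(a-a')$ for all real $a,a'$.

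Let $M_i=\frac12(P_{s_i}+P_{s_i'})$ and $M=\bigotimes_iM_i$. Then
\[
 \int\frac{P_{s_i}^2}{M_i}=1+\int\frac{(P_{s_i}-P_{s_i'})^2}{2(P_{s_i}+P_{s_i'})}\le1+\int\Big(\sqrt{P_{s_i}}-\sqrt{P_{s_i'}}\Big)^2\le e^{C\vp_0(u_i)} .
\]
The Cauchy--Schwarz inequality gives $P_s(F)^2\le e^{Cp}M(F)$, so $M(F)\ge e^{-Cp}$. Likewise $M(F')\ge e^{-Cp}$.

Apply \eqref{talagrand} to the parts of $F$ and $F'$ lying in $\prod_iI_i$. We get $y\in F'$ and a measure $\pi$ on $F$ such that the numbers $\alpha_i=\pi(\{x:\ x_i\ne y_i\})$ satisfy $\sum_i\alpha_i^2\le Cp$. By convexity $\bar x=\int U\dd\pi$ belongs to $A$. Also $U(y)\in B$ and
\[
 |U_i(y_i)-\bar x_i|\le\alpha_i\,\omega_i(K_i,u_i+3).
\]
Lemma \ref{determ} with $\tau_i=\max\{\alpha_i,u_i\}$ yields $\dist(A,B)\le C\rho(Cp)$.

\medskip
We turn to the lower bound. Fix $t_1\ge\dots\ge t_n\ge0$ with $\sum_k\vp_0(t_k)\le p$, and put
\[
 \alpha_k=\min\{t_k,1\},\quad h_k=H_k(\max\{t_k,1\}),\quad w_k=\lceil\max\{t_k,1\}\rceil,\quad v_k=\alpha_kh_k=H_k(t_k).
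\]
We must show that $\|v\|\le Cr(Cp)$.

\textit{Step 1.} A pair $(i,a)$, where $a\ge0$ is an integer, is given the \emph{weight} $e^{-a}$. We call it an \emph{upper pair of rank $k$} if
\begin{equation}\label{pair}
 U_i(a+2w_k)-U_i(a)\ge h_k/2,
\end{equation}
and a \emph{lower pair of rank $k$} if $U_i(-a)-U_i(-a-2w_k)\ge h_k/2$. If $\omega_i(m,w_k)\ge h_k$, then $(i,(|m|-w_k)_+)$ is of one of these two kinds. By the definition of $h_k$, there is therefore a family of pairs of rank $k$, all of the same kind and with distinct indices $i$, of total weight at least $k/2$. We call $k$ upper or lower according to the kind of this family. Reflecting $\mu$, that is, replacing each $U_i(s)$ by $-U_i(-s)$, exchanges the two kinds and does not change $r$ or $H_k$.

\textit{Step 2.} We show that $h_1\le2r(9p)$. We may assume that the rank $1$ is upper. Choose a subfamily $\{(i,a_i)\}_{i\in J}$ of total weight in $[1/2,1]$, and let
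\[
 A=\Big\{x:\ \sum_{i\in J}(x_i-U_i(a_i))_+\le0\Big\},\qquad B=\{x:\ x_i\ge U_i(a_i+2w_1)\text{ for some }i\in J\}.
\]
Then $\mu(A)\ge1-\frac12\sum_Je^{-a_i}\ge\frac12$ and $\dist(A,B)\ge h_1/2$. Since $w_1\le3p$, we also have $\mu(B)\ge1-\exp(-e^{-2w_1}/4)\ge e^{-9p}$.

From now on we may thus assume that $\|v\|\ge2048\,h_1$.

\textit{Step 3.} We construct the convex set. The vector $v$ is non-increasing, so there is $\theta_1\ge\dots\ge\theta_n\ge0$ with dual norm $\|\theta\|_*\le1$ and $\sum_k\theta_kv_k=\|v\|$. Note that $\theta_1\le1$ and $\|v\|\le3h_1+4\sum_{l\le n/4}\theta_{4l}v_{4l}$. After a reflection if necessary, the set $\mathcal L$ of those $l\le n/4$ for which $4l$ is upper satisfies
\begin{equation}\label{mass}
 \sum_{l\in\mathcal L}\theta_{4l}\alpha_{4l}h_{4l}\ge\|v\|/16 .
\end{equation}
For $l\in\mathcal L$, in increasing order, choose pairwise disjoint finite families $\mathcal F_l$ of upper pairs of rank $4l$, each of total weight in $[1,2]$. This is possible because weight $2l$ is available, at most $2(l-1)$ has been used, and each pair weighs at most $1$. With $\max\emptyset=0$, define
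\[
 g_i(x)=\int_{-\infty}^x\max\{\theta_{4l}:\ (i,a)\in\mathcal F_l,\ U_i(a)<y\}\dd y,\qquad g(x)=\sum_ig_i(x_i).
\]
Each $g_i$ is convex and non-decreasing. Let $m$ be a median of $g(X)$ and let $A=\{g\le m\}$.

\textit{Step 4.} We perturb $E$. If $E_i\in(a-1,a]$ and $(i,a)\in\mathcal F_l$, then with probability $\alpha_{4l}$, independently of everything else, we \emph{move} the $i$-th coordinate. This means that we put $E_i'=E_i+d_l$, where $d_l=2w_{4l}+1$. In all other cases $E_i'=E_i$. We claim that $\mathcal H(\mathrm{law}(E')\,|\,\nu_n)\le Cp$.

The coordinates of $E'$ are independent. On a cell $(b-1,b]$, the density of $E_i'$ with respect to $\nu$ has the form $1-\beta+u$. Here $\beta=\alpha_{4l}$ if $(i,b)\in\mathcal F_l$, and $\beta=0$ if $(i,b)$ is in no family. The inflow $u\ge0$ is at most $\sum\alpha_{4l}e^{d_l}$, the sum being over the pairs $(i,a)\in\mathcal F_l$ with $a+d_l=b$. The convex function $\Phi(x)=x\ln x-x+1$ satisfies
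\[
 \Phi(1-\beta+u)\le\Phi(1-\beta)+\Phi(1+u)\le\beta^2+u\ln(1+u).
\]
We have $e^{-b}/4\le\nu((b-1,b])\le e^{-b}$ for integers $b\ge0$. So the term $\beta^2$ contributes at most $2e^{-b}\vp_0(t_{4l})$ to the entropy.

The pairs flowing into a given cell have distinct shifts. Let $(i,a)\in\mathcal F_l$ be the one with the largest shift. If there is any other, then $w_{4l}\ge2$ and so $\alpha_{4l}=1$. In either case $u\le2\alpha_{4l}e^{d_l}$. Hence the inflow contributes at most
\[
 2e^{-a}\alpha_{4l}\ln(1+2\alpha_{4l}e^{d_l})\le Ce^{-a}\vp_0(t_{4l}),
\]
because $d_l=3$ if $t_{4l}\le1$, and $d_l\le2t_{4l}+3$ otherwise. Each pair is charged at most twice, and each family has weight at most $2$. The claim follows.

\textit{Step 5.} We show that $Y=U(E')$ is likely to be far from $A$. Put $\zeta_i=\theta_{4l}h_{4l}/2$ if the $i$-th coordinate was moved using a pair from $\mathcal F_l$, and $\zeta_i=0$ if it was not moved. These variables are independent and lie in $[0,h_1/2]$. By \eqref{mass} their sum $\Gamma$ has $\E\Gamma\ge\|v\|/128\ge16h_1$. Its variance is at most $h_1\E\Gamma/2$, so Chebyshev's inequality gives $\Gamma\ge\|v\|/256$ with probability at least $7/8$.

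Let $N_l$ be the number of indices $i$ such that $E_i>a-1$ for some $(i,a)\in\bigcup_{j\le l}\mathcal F_j$. Then $\E N_l\le el$. By \eqref{poisson}, with probability at least $1-\sum_{l\ge1}(e^2/10)^{10l}\ge7/8$ we have $N_l\le10l$ for all $l$. Consequently, with probability at least $1/4$,
\begin{equation}\label{good}
 g(X)\ge m,\qquad\Gamma\ge\|v\|/256,\qquad N_l\le10l\ \text{ for all }l\ge1.
\end{equation}

Fix such an outcome. If the $i$-th coordinate was moved from $(a-1,a]$, put
\[
 z_i=U_i(a),\qquad\chi_i=\max\{\theta_{4j}:\ (i,a')\in\mathcal F_j,\ a'\le a\}.
\]
Otherwise put $z_i=X_i$, and let $\chi_i$ be the left derivative of $g_i$ at $X_i$. In both cases $\chi_i$ is a subgradient of $g_i$ at $z_i$, and $z_i\ge X_i$. Thus $g(z)\ge m$, and for every $x\in A$
\[
 \langle\chi,x-z\rangle\le g(x)-g(z)\le0 .
\]
On the other hand, a moved coordinate has $E_i'>a+2w_{4l}$, so \eqref{pair} gives $\langle\chi,Y-z\rangle\ge\Gamma$.

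Each non-zero $\chi_i$ equals $\theta_{4j}$ for some $(i,a')\in\mathcal F_j$ with $E_i>a'-1$. So \eqref{good} gives $\chi^*_{10l+1}\le\theta_{l+1}$ for $l\ge0$, and $\|\chi\|_*\le10$ by \eqref{split}. We conclude that $10\|Y-x\|\ge\langle\chi,Y-x\rangle\ge\Gamma$ for all $x\in A$.

Therefore $Y$ lies in $B=\{y:\ \dist(y,A)\ge\|v\|/2560\}$ with probability at least $1/4$. By Step 4 and \eqref{change}, $\mu(B)\ge e^{-Cp}$. This proves $\|v\|\le Cr(Cp)$.
\end{proof}

\section{Proof of Theorem \ref{borel}}\label{sec3}

In this section the norm is Euclidean. We need a counterpart of Lemma \ref{determ} for small shifts.

\begin{lem}\label{determ2}
Let $K$ be regular, let $p\ge1$, and let $\tau_i\in[0,1]$ satisfy $\sum_i\tau_i^2\le p$. Then
\[
 \sum_ib_i(\tau_i)^2\le C\big(\rho(17)^2+\sigma(Cp)^2\big).
\]
\end{lem}

\begin{proof}
Let $t_k$ be the smallest number of the form $2^{-j}$, $j\ge0$, which is at least $\max\{\tau_k^*,1/k\}$. Then $j\le k$, the sequence $t_k$ is non-increasing, and $\sum_kt_k^2\le Cp$. By \eqref{reg2}, fewer than $3001k$ of the numbers $b_i(\tau_i)$ exceed $L_k(t_k)$. By \eqref{reg1} with $k=1$, all of them satisfy $b_i(\tau_i)\le\omega_i(K_i,7)\le H_1(17)\le\rho(17)$. Hence their squares sum to at most $3000\rho(17)^2+3001\sum_kL_k(t_k)^2$.
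\end{proof}

\begin{proof}[Proof of Theorem \ref{borel}]
We begin with the upper bound. Let $\mu(A),\mu(B)\ge e^{-p}$. Apply Lemma \ref{window} to $F=U^{-1}(A)$ and $F'=U^{-1}(B)$, now with $\xi$ uniform on $[-1,1]$. Then $P_a$ is $\nu$ conditioned on $[a-1,a+1]$, and its density on this interval lies between $1/15$ and $4$. Let $Q=P_s(\,\cdot\,|F)$ and $Q'=P_{s'}(\,\cdot\,|F')$. Put $J=\{i:\ u_i\ge1\}$, so that $\#J\le Cp$.

\textit{Step 1.} We couple each of the pairs $(Q,P_s)$, $(P_{s'},P_s)$ and $(Q',P_{s'})$ as follows. At stage $i$, the $i$-th coordinates $x_i,y_i$ are the quantiles of the two conditional laws given the past, evaluated at a common fresh uniform variable. Given the past, $y_i$ has law $P_{s_i}$ or $P_{s_i'}$. We claim that there are numbers $\tau_i$, determined before stage $i$, with
\begin{equation}\label{predict}
 |x_i-y_i|\le\tau_i\quad(i\notin J),\qquad\E\sum_{i\notin J}\tau_i^2\le C_0p,
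\end{equation}
where $C_0$ is universal.

For the first and third pair, let $\delta_i$ be the total variation distance between the two conditional laws. Both laws are supported in one interval, on which the second has density at least $1/15$. So we may take $\tau_i=15\delta_i$. Pinsker's inequality and the chain rule give $2\,\E\sum_i\delta_i^2\le p+\ln2$. For the second pair, the distribution functions of $P_{s_i}$ and $P_{s_i'}$ differ by at most $Cu_i$, and their supports are translates by at most $u_i$. So we may take $\tau_i=Cu_i$.

\textit{Step 2.} Consider one of the three couplings. For $i\notin J$ let $\epsilon_i$ be the indicator of the event that $\tau_i\le1$ and $\sum_{j\le i,\,j\notin J}\tau_j^2\le10C_0p$. This event is determined before stage $i$. When it occurs,
\[
 \E\big[(U_i(x_i)-U_i(y_i))^2\,\big|\,\text{past}\big]\le4\int_{K_i-4}^{K_i+4}(U_i(a+\tau_i)-U_i(a-\tau_i))^2\dd a\le Cb_i(\tau_i)^2 .
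\]
Lemma \ref{determ2} applies to $(\epsilon_i\tau_i)$ for every outcome, so
\[
 \E\sum_{i\notin J}\epsilon_i(U_i(x_i)-U_i(y_i))^2\le C\big(\rho(Cp)+\sigma(Cp)\big)^2 .
\]
By Markov's inequality and \eqref{predict}, with probability at least $4/5$ the last sum is at most ten times this bound and also $\sum_{i\notin J}\tau_i^2\le10C_0p$.

On this event, the indices not yet accounted for lie in $J$ or have $\tau_i>1$. There are at most $Cp$ of them, and they satisfy $|U_i(x_i)-U_i(y_i)|\le\omega_i(K_i,u_i+3)$. Apply Lemma \ref{determ} to the sequence equal to $\max\{u_i,1\}$ at these indices and to $0$ elsewhere. Altogether, with probability at least $4/5$,
\[
 |U(x)-U(y)|_2\le C\big(\rho(Cp)+\sigma(Cp)\big).
\]
Glue the three couplings along their common marginals. With positive probability all three bounds hold and the two end points lie in $F$ and $F'$. This gives the required estimate of $\dist(A,B)$.

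\medskip
We pass to the lower bound. Since $r\le\bar r$, Theorem \ref{convex} gives $\rho(p)\le C\bar r(Cp)$, and only $\sigma(p)$ remains. Fix $1\ge t_1\ge\dots\ge t_n\ge0$ with $\sum_kt_k^2\le p$. Put
\[
 h_k=L_k(t_k),\qquad V=\sum_kh_k^2,\qquad\kappa=H_1(3).
\]
Since $\gamma_i(m,t)\le\omega_i(m,3)$, we have $h_k\le\kappa\le\rho(3)$. We may therefore assume that $V\ge1152\kappa^2$.

\textit{Step 3.} Give the pair $(i,m)$, $m\in\Z$, the weight $e^{-|m|}$. By the definition of $\kappa$, the pairs with $\omega_i(m,3)>\kappa$ have total weight at most $2/(1-e^{-1})<4$. We discard them. The pairs with $\gamma_i(m,t_{6l})\ge h_{6l}$ have total weight at least $6l$. So for $l\le n/6$ we can successively choose disjoint finite families $\mathcal F_l$ of such pairs, none of them discarded, each family of total weight in $[1,2]$. Define
\[
 \psi_i(s)=\max_l\ \max_{m:\,(i,m)\in\mathcal F_l}t_{6l}\Big(1-\tfrac12\dist(s,[m,m+1])\Big)_+,\qquad E_i'=E_i+\psi_i(E_i),
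\]
and let $Y=U(E')$. Since $|\psi_i'|\le1/2$, the map $s\mapsto s+\psi_i(s)$ is increasing.

A change of variables and the identity $\int\psi_i'\dd\nu=\int\sgn(s)\psi_i(s)\dd\nu(s)$ give
\begin{align*}
 \mathcal H(\mathrm{law}(E_i')\,|\,\nu)&=\int\big(|s+\psi_i|-|s|-\sgn(s)\psi_i\big)\dd\nu+\int\big(\psi_i'-\ln(1+\psi_i')\big)\dd\nu\\
 &\le\sup_{[-1,0]}\psi_i^2+\int(\psi_i')^2\dd\nu\le C\sum_l\ \sum_{m:\,(i,m)\in\mathcal F_l}e^{-|m|}t_{6l}^2 .
\end{align*}
Here we used that the first integrand vanishes unless $-\psi_i(s)<s\le0$, and is at most $2\psi_i(s)$. Summing over $i$ we get $\mathcal H(\mathrm{law}(E')\,|\,\nu_n)\le Cp$.

\textit{Step 4.} Put $\zeta_i=(U_i(E_i+t_{6l})-U_i(E_i))^2$ if $E_i\in[m,m+1)$ and $(i,m)\in\mathcal F_l$, and $\zeta_i=0$ otherwise. These variables are independent, and $\zeta_i\le\min\{\kappa^2,(Y_i-X_i)^2\}$. The density of $\nu$ on $[m,m+1]$ is at least $e^{-|m|}/6$, and $V\le5\kappa^2+6\sum_lh_{6l}^2$. So their sum $\Gamma$ satisfies $\E\Gamma\ge V/72\ge16\kappa^2$. By Chebyshev's inequality, $|Y-X|_2^2\ge\Gamma\ge V/144$ with probability at least $3/4$.

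The set $\{(U_i(s),U_i(s+\psi_i(s))):\ s\in\R\}$ is monotone. It is therefore contained in the graph of the subdifferential of a lower semicontinuous convex function $\phi_i:\R\to(-\infty,\infty]$. Put $g(x)=2\sum_i\phi_i(x_i)-|x|_2^2$. The subgradient inequalities say that
\[
 |Y-x|_2^2+g(x)\ge|Y-X|_2^2+g(X),\qquad x\in\R^n .
\]
Let $m$ be a median of $g(X)$ and let $A=\{g\le m\}$. On the event $g(X)\ge m$ we get $\dist(Y,A)\ge|Y-X|_2$. Thus $\dist(Y,A)\ge\sqrt V/12$ with probability at least $1/4$. By \eqref{change}, $\sqrt V\le12\,\bar r(Cp)$.
\end{proof}

\section{Concentration properties}\label{sec4}

\begin{proof}[Proof of Corollary \ref{body}]
Let $C$ be the constant of Theorem \ref{convex}. For $\varepsilon>0$, apply the theorem to the norm with unit ball $D_{Cp}+\varepsilon B_2^n$. In this norm $\rho(Cp)\le1$, so $R(p)\le C$. Hence the points at distance more than $C$ from $A$ have measure at most $e^{-p}$. The set $A+CD_{Cp}$ is closed, and letting $\varepsilon\to0$ proves the first assertion.

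For the second, use the norm with unit ball $D$. Every set of measure at least $e^{-Cp}$ meets $A+D$, so $r(Cp)\le1$. Then $\rho(p)\le C$, which means that $D_p\subset CD$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{functions}]
Let $m=\med_\mu f$ and $a>R(p)$. The set $\{f\le m\}$ is convex and lies at distance at least $a$ from $\{f\ge m+a\}$. So the latter set has measure less than $e^{-p}$. The same argument for the convex set $\{f\le m-a\}$ and the set $\{f\ge m\}$ bounds the lower tail. For the converse take $f=\dist(\cdot,A)$, where $A$ nearly attains $r(Cp)$. The statement about Lipschitz functions follows from Theorem \ref{borel} in the same way.
\end{proof}

We finish with four examples. In the last three the norm is Euclidean, and $\asymp$ allows constants depending on the parameter $\alpha$ or $\beta$.

\medskip\noindent\textit{The dimension-free case.} Let all marginals equal $\eta$, so that $\omega_i=\omega$ does not depend on $i$. Then
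\[
 H_k(t)=\max_{|m|\le\ln(n/k)}\omega(m,t),\qquad t\ge1 .
\]
Put $\Delta=\sup_m\omega(m,1)$. If $\Delta<\infty$, then $H_k(t)\le2\Delta t$, and $D_p\subset C\Delta(\sqrt p\,B_2^n+pB_1^n)$ in every dimension. If $\Delta=\infty$, then $\rho(1)\ge H_1(1)\to\infty$ as $n\to\infty$. For symmetric $\eta$, finiteness of $\Delta$ is equivalent to \eqref{class}. So the concentration result of \cite{FMNW} is, up to constants, the limit $n\to\infty$ of Theorem \ref{convex}.

\medskip\noindent\textit{Subgaussian marginals.} Suppose that $\mu_i(\{|x|>a\})\le2e^{-a^2}$ for all $i$ and all $a>0$. Then $|U_i(s)|\le\sqrt{|s|+\ln4}$, so
\[
 H_k(t)^2\le C\min\{t,1\}^2\big(\ln(en/k)+t\big).
\]
This gives $\rho(p)\le C\sqrt{p\ln(en/p)}$ for $p\le n$, which is the bound of \cite{HT}. For each particular choice of subgaussian marginals, Theorem \ref{convex} replaces this worst case by the true order.

\medskip\noindent\textit{Stretched exponential tails.} Let the marginals be symmetric with $\mu_i(\{|x|>a\})=e^{-a^\alpha}$, where $0<\alpha<1$. Then $U_i(s)=\sgn(s)|s|^{1/\alpha}$ and $H_k(t)\asymp t(\ln(n/k)+t)^{1/\alpha-1}$ for $t\ge1$. Hence
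\[
 \rho(p)\asymp p\,(p+\ln n)^{1/\alpha-1}.
\]

\medskip\noindent\textit{A density with a zero.} Let each marginal have density proportional to $|x|^\beta$ on $[-1,1]$, where $\beta>1$. Near the origin $|U_i(s)|\asymp|s|^{1/(\beta+1)}$, and $U_i$ is Lipschitz away from the origin. So $H_k(t)\asymp\min\{t,1\}$ and $L_k(t)^2\asymp t^{(\beta+3)/(\beta+1)}$. For $1\le p\le n$ we obtain
\[
 R(p)\le C_\beta\sqrt p,\qquad \rho(p)\asymp\sqrt p,\qquad\sigma(p)\asymp\sqrt p\,\Big(\frac np\Big)^{\frac{\beta-1}{4\beta+4}} .
\]
Convex sets concentrate at the Gaussian rate. The exponent for Borel sets moves from the Gaussian one at $\beta=1$ to that of the discrete cube, $(pn)^{1/4}$, as $\beta\to\infty$.

\end{document}
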